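\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\sP{{\mathsf P}}
\newcommand\sE{{\mathsf E}}
\newcommand\cF{{\mathcal F}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{The optimal rate in the strong invariance principle\\ for geometrically mixing sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the best possible rate of strong approximation for bounded stationary sequences whose strong mixing coefficients decrease geometrically. The partial sums of every such sequence can be coupled with a Brownian motion with an error $O(\log n\log\log n)$, almost surely and in ${\mathbb L}^p$. The published rates for this class are of order $n^{1/4}$, up to logarithms. The factor $\log\log n$ cannot be removed, even for absolutely regular sequences taking finitely many values. Hence the rate $O(\log n)$ of Koml\'os, Major and Tusn\'ady fails under geometric mixing, and it fails by exactly this factor.

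\medskip
\noindent{\it MSC2020 subject classifications:} 60F17; 60E15; 60G10.
\end{abstract}

\section{Introduction}

Consider a strictly stationary sequence $(X_i)_{i\in\mathbb Z}$ of centered and bounded real random variables. Write $S_n=X_1+\dots+X_n$, and suppose that $\sigma^2=\sum_{k\in\mathbb Z}{\rm Cov}(X_0,X_k)$ converges. A strong invariance principle with rate $a_n$ is a construction of independent $N(0,\sigma^2)$ variables $Z_i$ whose partial sums $T_k$ satisfy
\begin{equation}\label{sip}
\max_{k\le n}|S_k-T_k|=O(a_n)\quad\text{almost surely, or in }{\mathbb L}^p .
\end{equation}
For independent variables, Koml\'os, Major and Tusn\'ady \cite{KMT} obtained $a_n=\log n$. By a theorem of B\'artfai \cite{Ba}, no smaller order is possible. This paper settles what becomes of their result when independence is replaced by geometric strong mixing.

\begin{Definition}
Let $\cF_k=\sigma(X_i,i\le k)$ and ${\mathcal G}_k=\sigma(X_i,i\ge k)$, and put
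\[
\alpha(k)=\sup\{|\PP(A\cap A')-\PP(A)\PP(A')| : A\in\cF_0,\ A'\in{\mathcal G}_k\}.
\]
The sequence is \emph{geometrically mixing} if, for some $a>0$,
\begin{equation}\label{GM}
\alpha(k)\le e^{-ak}\quad\text{for all }k\ge0 .
\end{equation}
For two random elements, $\beta(\zeta,\eta)$ is the total variation distance between their joint law and the product of their laws. We set $\beta(k)=\beta((X_i)_{i\le0},(X_i)_{i\ge k})$, so that $\alpha(k)\le\beta(k)$.
\end{Definition}
Since $\alpha(k)\le1/4$, any bound $\alpha(k)\le Ce^{-ck}$ implies \eqref{GM}.

For strongly mixing sequences, Merlev\`ede and Rio \cite{MR12} reached the rates $n^{1/p}$, up to logarithms, for $p\le3$. Dedecker, Merlev\`ede and Rio \cite{DMR}, whose paper is our starting point, went on to $p\le4$ for bounded variables. Under \eqref{GM} their theorems give $n^{1/4}(\log n)^{1/2+\epsilon}$ almost surely and $(n\log n)^{1/4}$ in ${\mathbb L}^2$. The exponent $1/4$ is also the limit of the results of Gou\"ezel \cite{Go} and Hafouta \cite{Ha}, although both assume exponentially weak dependence.

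Smaller rates have been obtained for processes that are built from independent pieces. Berkes, Liu and Wu \cite{BLW} get $o(n^{1/p})$, for any $p>2$, for functions of i.i.d.\ sequences under coupling conditions. Cuny, Dedecker, Korepanov and Merlev\`ede \cite{CDKM} get $O(\log^2n)$ on Young towers with exponential tails. Merlev\`ede and Rio \cite{MR15} get $O(\log n)$ for geometrically ergodic Markov chains that regenerate in one step. Condition \eqref{GM} provides no structure of this kind.

We prove that \eqref{GM} alone gives \eqref{sip} with
\[
a_n=\log n\,\log\log n ,
\]
and that this rate is optimal, even if $\beta(k)$ decreases geometrically.

In \cite{MR12,DMR}, each Gaussian block is a conditional quantile transform of the corresponding block of the sequence. The errors made in successive blocks are never corrected. With blocks of length $\ell$, they add up to about $(n/\ell)^{1/2}$, while the fluctuations inside the blocks are of order $\ell^{1/2}$. This is the origin of the exponent $1/4$.

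We replace the sequence by a Brownian motion from right to left, in windows of length about $a_n^2$. At each step we also modify the Brownian motion lying to the right, so that the error made at this step fades like $1/r$ at distance $r$. For this, the window has to be coupled with a Brownian path \emph{given} a later value of the process, that is, under an exponential change of measure. Such a change of measure need not preserve \eqref{GM}, and this is the main difficulty. We cut the window into independent pieces along a binary tree, whose depth is of order $\log\log n$. We then show that the error at the end of the window has small fluctuations under all the relevant changes of measure. The Gaussian isoperimetric inequality turns this estimate into the required conditional coupling.

Section \ref{S2} states two deviation inequalities, and Section \ref{S3} the main theorems. Examples, and the exact rate in the functional central limit theorem, are in Section \ref{S4}. The inequalities are proved in Section \ref{S5}, the upper bounds in Section \ref{S6} and the lower bound in Section \ref{S7}. The case $\sigma^2=0$ is left to Section \ref{S8}.

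The letters $c$ and $C$ denote positive constants that depend only on $a$, $\|X_0\|_\infty$ and $\sigma$, and may change from line to line. We write $\EE_0=\EE(\cdot\,|\cF_0)$ and $\|\xi\|_\psi=\inf\{x>0:\EE e^{|\xi|/x}\le2\}$. The probability space is assumed to carry a uniform random variable $\delta$ independent of $(X_i)$.

\section{Deviation inequalities}\label{S2}

The first inequality serves only as a tool. It is a weighted variant of Theorem 1 of Merlev\`ede, Peligrad and Rio \cite{MPR}. The proof uses their Cantor set, averaged over its translates.

\begin{Proposition}\label{bern}
Assume \eqref{GM}. If $n\ge2$ and the real numbers $\theta_i$ satisfy $\max_i|\theta_i|\le c/\log n$, then $\log\EE\exp(\sum_{i=1}^n\theta_iX_i)\le C\sum_{i=1}^n\theta_i^2$. Consequently, for nonempty $A\subset\{1,\dots,n\}$ and $x>0$,
\begin{equation}\label{tail}
\PP\Big(\Big|\sum_{i\in A}X_i\Big|\ge x\Big)\le2\exp\Big(-c\min\Big(\frac{x^2}{|A|},\frac x{\log n}\Big)\Big).
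\end{equation}
\end{Proposition}

The second inequality controls the deviation of $S_n$ from a Gaussian variable.

\begin{Theorem}\label{quant}
Assume \eqref{GM}. Let $D_n$ be the difference between $S_n$ and an $N(0,n\sigma^2)$ variable in the quantile coupling. Then $\|D_n\|_\psi\le C\log(2n)$ for all $n\ge1$.
\end{Theorem}

\begin{Remark}
Moments of fixed order of $D_n$ are studied in \cite{DMR22,LA} under mixing-type conditions, and in \cite{Ji} for functions of i.i.d.\ sequences. A logarithmic rate in \eqref{sip} calls for exponential moments.
\end{Remark}

\section{Application to strong approximations}\label{S3}

Our main result is the following coupling inequality.

\begin{Theorem}\label{main}
Assume \eqref{GM}. Let $n\ge2$ and $x\ge\max(3,\log n)$. There is a vector $(Z_1,\dots,Z_n)$ of independent $N(0,\sigma^2)$ variables, measurable for $\cF_n\vee\sigma(\delta)$ and independent of $\cF_0$, such that
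\[
\PP\Big(\max_{k\le n}|S_k-T_k|>Cx\log x\Big)\le e^{-x}.
\]
\end{Theorem}

\begin{Theorem}\label{asip}
Assume \eqref{GM}, and let $1\le p<\infty$. There is a sequence $(Z_i)_{i\ge1}$ of independent $N(0,\sigma^2)$ variables such that
\[
\max_{k\le n}|S_k-T_k|=O(\log n\log\log n)\quad\text{almost surely and in }{\mathbb L}^p .
\]
\end{Theorem}

The next theorem shows that this rate cannot be improved.

\begin{Theorem}\label{lower}
There is a centered, strictly stationary sequence taking four values, with $\sigma^2>0$ and $\beta(k)\le Ce^{-ck}$, which has the following property. For every i.i.d.\ centered Gaussian sequence $(Z_i)$ defined on the same space,
\[
\liminf_{n\to\infty}\ \frac{\max_{k\le n}|S_k-T_k|}{\log n\log\log n}\ge\frac1{16}\quad\text{almost surely.}
\]
\end{Theorem}

\begin{Remark}
The construction in Theorem \ref{main} depends on $x$. Unbounded or vector-valued variables, and other mixing rates, are not treated here.
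\end{Remark}

\section{Examples and applications}\label{S4}

\subsection{Markov chains}
Let $(\xi_i)$ be a stationary Markov chain with kernel $P$ and invariant law $\pi$. Let $X_i=f(\xi_i)-\pi(f)$, with $f$ bounded and measurable. By the Markov property, \eqref{GM} holds as soon as
\[
\sup_{\|h\|_\infty\le1}\|P^kh-\pi(h)\|_{{\mathbb L}^1(\pi)}\le Ce^{-ck}.
\]
This covers all geometrically ergodic chains, without the one-step minorization needed in \cite{MR15} (see the discussion in \cite[Section 4.1]{DMR}). It also covers every chain, irreducible or not, for which $P$ has spectral radius less than one on the centered functions of ${\mathbb L}^2(\pi)$.

\subsection{Rates in the functional central limit theorem}
Let $S(r)$ be the linear interpolation of $(S_k)$. Let $w_p(n)$ be the Wasserstein distance of order $p$, for the uniform norm on $C([0,1])$, between the laws of $n^{-1/2}S(n\,\cdot)$ and of $\sigma B$, where $B$ is a standard Brownian motion. Filling in $(T_k)$ with Brownian bridges costs $O(\sqrt{\log n})$ in ${\mathbb L}^p$. Hence, under \eqref{GM}, Theorem \ref{asip} gives
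\[
w_p(n)=O\big(n^{-1/2}\log n\log\log n\big)\quad\text{for every }1\le p<\infty .
\]
The bound of \cite[Section 4.4]{DMR} is $w_2(n)=O(n^{-1/4}(\log n)^{1/4})$. The estimates of Section \ref{S7} hold for any coupling. They show that, for the sequence of Theorem \ref{lower}, $w_p(n)$ is exactly of order $n^{-1/2}\log n\log\log n$.

\section{Proofs of the deviation inequalities}\label{S5}

We use the following classical facts.
\begin{itemize}
\item If $\zeta$ is $\cF_0$-measurable and $\xi$ is ${\mathcal G}_k$-measurable, the covariance inequalities of Ibragimov and Davydov (see \cite{Br}) give
\begin{equation}\label{cov}
\begin{split}
\|\EE_0\xi-\EE\xi\|_1&\le C\alpha(k)\|\xi\|_\infty,\\
\|\zeta(\EE_0\xi-\EE\xi)\|_1&\le C\alpha(k)^{1/2}\|\zeta\|_4\|\xi\|_4 .
\end{split}
\end{equation}
If $\xi$ takes at most $H$ values, summing over these values gives $\beta(\zeta,\xi)\le H\alpha(k)$.
\item Berbee's lemma \cite{Be}: there is a copy $\eta^*$ of $\eta$, independent of $\zeta$, with $\PP(\eta\ne\eta^*)=\beta(\zeta,\eta)$.
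\item Among the couplings of two laws on $\mathbb R$, the quantile coupling minimizes the expectation of every convex function of the difference \cite[Theorem 8.1]{Ma}.
\item On Polish spaces, couplings can be glued along a common marginal, and optimal couplings can be chosen measurably in a parameter \cite[Chapter 1 and Corollary 5.22]{Vi}.
\end{itemize}
Every construction below uses its own independent auxiliary randomness.

\subsection{Proof of Proposition \ref{bern}}
Put $J=\lceil\log_2n\rceil$ and $d_j=(4J)^{-1}+2^{-j/2}$, and let $\theta_i=0$ outside $[1,n]$. For $10\le j\le J$, delete from $\mathbb Z$ the first $\lfloor d_j2^j\rfloor$ points of each interval $[k2^j,(k+1)2^j[$. The remaining set $K$ is $2^J$-periodic and has density $\pi\ge1/2$. Thus $\theta_i$ is the average of $\theta'_i=\pi^{-1}\theta_i{\bf 1}_{i-w\in K}$ over the integers $w\in\,]-2^J,0]$. By convexity it suffices to treat the weights $\theta_i'$ for a fixed $w$.

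Let $\Lambda(I)=\log\EE\exp(\sum_{i\in I}\theta_i'X_i)$, which is nonnegative. Let $I$ be the translate by $w$ of a dyadic interval of length $2^{j+1}$, with $10\le j\le J$, and let $I'$ and $I''$ be its halves. The weights carried by the two halves are at distance at least $d_j2^j$. Apply \eqref{cov} to $\exp(\sum_{I'}\theta'_iX_i)-1$ and $\exp(\sum_{I''}\theta'_iX_i)-1$, and use $|e^y-1|\le|y|e^{|y|}$. If $c$ is small, we get
\begin{align*}
\Lambda(I)-\Lambda(I')-\Lambda(I'')&\le C2^j\exp\big(C2^j\max_i|\theta_i|-ad_j2^j\big)\sum_{i\in I}\theta_i^2\\
&\le C2^je^{-a2^{j/2}}\sum_{i\in I}\theta_i^2 .
\end{align*}
For $|I|\le2^{10}$, Hoeffding's lemma gives $\Lambda(I)\le C\sum_I\theta_i^2$. Since $[1,n]\subset w+[0,2^{J+1}[$, the first assertion follows by summing over $j$. Markov's inequality then gives \eqref{tail}. \qed

\medskip
From here to the end of Section \ref{S6}, we assume $\sigma>0$ and normalize so that $\sigma=1$.

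\subsection{A decoupling lemma}
The next lemma makes a vector independent of the past by changing, with high probability, only its first coordinate. It is important that the construction does not depend on $\xi'$.

\begin{Lemma}\label{cut}
Let $\zeta$ be a random vector, $\eta$ a finitely valued variable and $\xi$ a bounded real variable. From $(\zeta,\xi,\eta)$ one can construct a copy $(\xi^*,\eta^*)$ of $(\xi,\eta)$, independent of $\zeta$, with the following property. If $\xi'$ is any finitely valued variable with $|\xi-\xi'|\le d$, and $\beta=\beta(\zeta,(\xi',\eta))$, then
\[
\PP(\eta\ne\eta^*)\le\beta,\qquad\EE(|\xi-\xi^*|-2d)_+\le4\|\xi\|_\infty\beta .
\]
\end{Lemma}

\begin{proof}
Take $\eta^*$ from Berbee's lemma applied to $(\zeta,\eta)$. Let $K_y$ be the law of $\xi$ given $\eta=y$. Given $(\zeta,\eta^*)$, let $\xi^*$ have law $K_{\eta^*}$ and be quantile coupled with $\xi$. Then $(\xi^*,\eta^*)$ has the right law and is independent of $\zeta$.

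The law of $(\zeta,\eta^*,\xi')$ and the product law $P_\zeta\otimes P_{(\eta,\xi')}$ are at distance at most $2\beta$, and they have the same marginal on the first two coordinates. So there is $\xi''$ such that $(\zeta,\eta^*,\xi'')$ has the product law and $\PP(\xi'\ne\xi'')\le2\beta$. Draw $\bar\xi$ from the law of $\xi$ given $(\eta,\xi')=(\eta^*,\xi'')$. Given $(\zeta,\eta^*)$, it has law $K_{\eta^*}$. Moreover $|\xi-\bar\xi|\le2d$ when $\xi'=\xi''$. The second inequality therefore holds for $\bar\xi$, and by optimality of the quantile coupling it holds for $\xi^*$.
\end{proof}

\subsection{Conditional Laplace transforms}
Let $u$ be an integer, always assumed larger than a suitable constant. It will be of order $\log n$ in Theorem \ref{asip}. Put
\[
\tau=\log u,\qquad\ell=\lceil u\tau^2\rceil,\qquad N=N(u)=u\ell,\qquad\lambda=\sqrt N\sim u\log u .
\]
A factor $e^{Cu\tau}$ is absorbed by a factor $e^{-c\ell}$. We use this without comment.

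For $0\le i<2u$, \emph{block} $i$ is $]i\ell,(i+1)\ell]$. Its first $g_i$ points form its \emph{gap}, and the others its \emph{core}. Here $g_0=\ell$ and, for $i\ge1$,
\[
g_i=2^{j(i)}\lceil8a^{-1}\log\ell\rceil\le\ell/2,
\]
where $2^{j(i)}$ is the largest power of $2$ dividing $i$. Let $V_i$ and $U_i$ be the sums of the $X_k$ over the gap and over the core, so that $V_0=S_\ell$ and $U_0=0$. With $\gamma_i=\sqrt{g_i}+\tau$, we have
\begin{equation}\label{gam}
\gamma_i\le2\sqrt\ell,\qquad\sum_{i<2u}\gamma_i^2\le C\ell .
\end{equation}
The letter $M$ always denotes a number $m\ell$, with $m$ an integer and $2\le m\le2u$.

For complex $s_i,z_i$ and $A\subset\{0,\dots,2u-1\}$, put $f_i=\exp(s_iV_i+z_iU_i)$ and $f_A=\prod_{i\in A}f_i$. The parameters are \emph{admissible} if $|s_i|\le c_*/\tau$ and $|z_i|\le\ell^{-1/2}$. Put also
\[
\Theta(x)=\exp\big(c_*\min(x^2/\ell,|x|/\tau)\big).
\]
By Proposition \ref{bern}, we can fix $c_*$ so small that $\EE\Theta(S_\ell)\le C_*$ for a constant $C_*$, and that, even for parameters twice as large as admissible,
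\begin{equation}\label{apriori}
\|f_A\|_4\le\exp\Big(C\sum_{i\in A}(1+g_i\tau^{-2})\Big)\le e^{Cu}.
\end{equation}

A \emph{past} is a value of $(X_i)_{i\le0}$. We write $\sP$ and $\sE$ for the probability and the expectation given a past. The past is \emph{good} if $\sE\Theta(S_\ell)\le2C_*+2$. We set
\[
\mu=\sE S_\ell,\qquad v=\sE(S_\ell-\mu)^2-\ell .
\]
For a good past, $|\mu|\le C\sqrt\ell$ and $-\ell\le v\le C\ell$.

\begin{Lemma}\label{reg}
With $\varepsilon=e^{-c\ell}$, the following statements hold for all pasts outside a set of probability at most $\varepsilon$. They also hold with $\sE=\EE$.
\begin{enumerate}
\item[(i)] For all admissible parameters, $|\sE f_{A\cup A'}-\sE f_A\,\sE f_{A'}|\le\varepsilon$ if ${\rm dist}(A,A')\ge2$, and $|\sE f_A-\EE f_A|\le\varepsilon$ if $0\notin A$.
\item[(ii)] For all $M$, the mean and the variance of $S_M$ under $\sP$ are within $\varepsilon$ of $\mu$ and of $M+v$.
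\end{enumerate}
\end{Lemma}
Such pasts are called \emph{regular}.

\begin{proof}
Suppose that $A$ lies strictly to the left, and $A'$ strictly to the right, of some index $i\ge0$. We allow $A=\emptyset$. By \eqref{cov} and \eqref{apriori}, the variable $\EE_0f_{A\cup A'}-\EE_0f_A\,\EE f_{A'}$ has ${\mathbb L}^1$-norm at most $e^{Cu-a\ell/2}$, also for doubled parameters. It is analytic in the $4u$ parameters. By Cauchy's formula, its largest modulus over the admissible polydisc is at most $2^{4u}$ times the mean of its modulus over the torus of doubled radii. The same argument applies to $\EE_0f_A$. There are at most $C^u$ pairs $(A,A')$. So, outside a set of pasts of probability $e^{-c\ell}$, we have for all such pairs, all $A''$ and all admissible parameters
\[
|\sE f_{A\cup A'}-\sE f_A\,\EE f_{A'}|\le e^{-a\ell/5},\qquad|\sE f_{A''}|\le e^{a\ell/10}.
\]
These bounds also hold for $\sE=\EE$.

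For any $A$, let $\pi(A)$ be the product of $\EE f_J$ over the maximal intervals $J$ of $A$, with $\sE f_J$ in place of $\EE f_J$ if $0\in J$. Removing the intervals from right to left and using \eqref{apriori}, we get $|\sE f_A-\pi(A)|\le e^{Cu-a\ell/5}$. If ${\rm dist}(A,A')\ge2$, then $\pi(A\cup A')=\pi(A)\pi(A')$. This proves (i).

For $1\le i\le j$, one of $i$ and $j-i$ is at least $j/2$. Hence \eqref{cov} gives
\[
\|\EE_0X_j\|_1+\|\EE_0(X_iX_j)-\EE(X_iX_j)\|_1\le Ce^{-aj/2}.
\]
Also $|\EE(S_j^2-S_{j-1}^2)-1|\le Ce^{-aj}$. Summing over $j>\ell$ and applying Markov's inequality gives (ii).
\end{proof}

In Lemmas \ref{cluster}--\ref{far}, $\sP$ is either $\PP$ or the probability given a good regular past. The next proof adapts Heinrich's method for $m$-dependent variables \cite{He}, in the inductive form that Dobrushin \cite{Do} gave to cluster expansions.

\begin{Lemma}\label{cluster}
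There is a constant $c_0\in\,]0,1]$ such that the following holds whenever $|s_i|\le4c_0/\gamma_i$ and $|z_i|\le c_0/\sqrt\ell$ for all $i$.
\begin{enumerate}
\item[(i)] For $i\in A$, $|\sE f_A-\sE f_{A\setminus\{i\}}|\le\frac12|\sE f_{A\setminus\{i\}}|$. In particular $4^{-u}\le|\sE f_A|\le4^u$.
\item[(ii)] If all the $s_i$ vanish, $H\subset A$, and $s$ is real with $|s|\le c/\tau$, then
\[
\Big|\sE\Big(f_A\prod_{i\in H}e^{sV_i}\Big)\Big|\le|\sE f_A|\prod_{i\in H}Ce^{Cs^2g_i}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
For real $s,z$ with $|s|\le c_*/\tau$ and $|z|\le\ell^{-1/2}$, we have
\begin{equation}\label{one}
\sE e^{sV_i}\le Ce^{Cs^2g_i},\qquad\sE e^{zU_i}\le C .
\end{equation}
For $i=0$ this holds because the past is good. For $i\ge1$ it follows from Proposition \ref{bern} and Lemma \ref{reg}(i). Thus $V_i/\gamma_i$ and $U_i/\sqrt\ell$ have uniformly exponential tails. For small $c_0$, the norm of $f_i-1$ in ${\mathbb L}^2(\sP)$ is therefore at most $b=1/100$.

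Let $\emptyset\ne H\subset A$. For $j\notin H$, put $\varphi_j=f_j-1$ and $b_j=b$. For $i\in H$, we make the same choice in case (i). In case (ii) we put $\varphi_i=f_ie^{sV_i}$ and $b_i=Ce^{Cs^2g_i}\ge1$. By \eqref{one}, $\sE|\varphi_j|^2\le b_j^2$ for all $j$. Write $\varphi_J=\prod_{j\in J}\varphi_j$.

Expand $f_{A\setminus H}=\prod_{j\in A\setminus H}(1+\varphi_j)$, multiply by $\varphi_H$, and in each term single out the maximal intervals that meet $H$. This gives
\[
\varphi_Hf_{A\setminus H}=\sum_J\varphi_Jf_{A\setminus J^+},\qquad J^+=\{j:{\rm dist}(j,J)\le1\}.
\]
The sum runs over the sets $J$ with $H\subset J\subset A$ all of whose maximal intervals meet $H$.

Each $|\varphi_j|^2$ is a signed sum of at most four exponentials with admissible parameters. Let $J'$ be the set of even points, or of odd points, of $J$. Removing its points one by one with Lemma \ref{reg}(i), and using $b_j\ge b$, we get
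\[
\sE|\varphi_{J'}|^2\le(1+C^u\varepsilon)\prod_{j\in J'}b_j^2 .
\]
By the Cauchy--Schwarz inequality, $|\sE\varphi_J|\le2\prod_{j\in J}b_j$. One more application of Lemma \ref{reg}(i) yields
\begin{equation}\label{exp}
|\sE(\varphi_Hf_{A\setminus H})|\le2\sum_J|\sE f_{A\setminus J^+}|\prod_{j\in J}b_j+C^u\varepsilon .
\end{equation}

We prove (i) by induction on $|A|$, taking $H=\{i\}$. The sets $J$ are then intervals containing $i$, and at most $k$ of them have $k$ points. The induction hypothesis gives $|\sE f_{A\setminus J^+}|\le2^{|J|+1}|\sE f_{A\setminus\{i\}}|$ and $|\sE f_{A\setminus\{i\}}|\ge4^{-u}$. Since $4\sum_{k\ge1}k(2b)^k<1/4$, (i) follows from \eqref{exp}.

For (ii), part (i) gives $|\sE f_{A\setminus J^+}|\le2^{|J|+2|H|}|\sE f_A|$. A set $J$ is obtained by attaching some points to the left and some to the right of each point of $H$. Hence $\sum_J(2b)^{|J\setminus H|}\le(1-2b)^{-2|H|}$, and (ii) follows from \eqref{exp}.
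\end{proof}

From now on, $z_0=c_0/(4\sqrt\ell)$. Note that $Nz_0^2=c_0^2u/16$.

\begin{Lemma}\label{lap}
Let $M=m\ell$, $U=\sum_{i<m}U_i$ and $V=\sum_{i<m}V_i$.
\begin{enumerate}
\item[(i)] For complex $|z|\le z_0$, $\sE e^{zS_M}=\exp(\mu z+(M+v)z^2/2+h(z))$, where $h$ is analytic, $h(0)=0$ and $|h'(z)|\le CN|z|^2+e^{-u}$.
\item[(ii)] Let $t$ be real with $|t|\le z_0$, and let $\tilde Q$ be the probability proportional to $e^{tU}\sP$. The mean $\tilde d$ of $V$ under $\tilde Q$ satisfies $|\tilde d|\le C\lambda$, and $E_{\tilde Q}\,e^{s(V-\tilde d)}\le e^{Cs^2\ell}$ for real $|s|\le c/\tau$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Let $\Lambda(z)=\log\sE e^{zS_M}$ and $\Lambda_0(z)=\log\EE e^{z(S_M-S_\ell)}$. By Lemmas \ref{cluster}(i) and \ref{reg}(i), both are analytic for $|z|\le4z_0$, and on this disc $|\Lambda_0|\le2u$ and $|\Lambda-\Lambda_0|\le1$. In particular the Taylor coefficients $a_k$ of $\Lambda_0$ satisfy $|a_k|\le2u(4z_0)^{-k}$.

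They also satisfy $|a_k|\le Nk^{Ck}$ for $k\ge2$, which is a crude form of the cumulant bounds of \cite{SS}. Indeed, let $d\ge1$ be the largest spacing of $i_1\le\dots\le i_k$. The joint cumulant of $X_{i_1},\dots,X_{i_k}$ would vanish if the two sides of this spacing were independent. So the moment--cumulant formula and \eqref{cov} bound it by $k^{Ck}e^{-ad}$, and this bound also holds for $d=0$. There are at most $2N(d+1)^{k-1}$ such tuples, and we sum over $d$.

We use the second bound on $a_k$ for $k\le\tau^2$, where $k^Cz_0\le1/2$, and the first for $k>\tau^2$. This gives $|\Lambda_0'''|\le CN$ for $|z|\le z_0$. By Cauchy's inequality, $|\Lambda'''-\Lambda_0'''|\le C\ell^{3/2}\le CN$ on the same disc. Lemma \ref{reg}(ii) identifies $\Lambda'(0)$ and $\Lambda''(0)$, and (i) follows.

(ii) Let $\Psi(y)=\log E_{\tilde Q}\exp(\sum_{i<m}y_iV_i/\gamma_i)$. By Lemma \ref{cluster}(i), $\Psi$ is analytic for $\|y\|_\infty\le4c_0$. Moreover, for each $i$, it is the sum of an analytic function bounded by $1$ and of a function that does not depend on $y_i$. Hence $|\partial_i\Psi|\le C$ for $\|y\|_\infty\le2c_0$. In particular $|E_{\tilde Q}V_i|\le C\gamma_i$, and \eqref{gam} gives $|\tilde d|\le C\sqrt{u\ell}=C\lambda$.

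Apply Cauchy's inequality to $\partial_i\Psi$ along the directions whose coordinates all have modulus one. We obtain $\sum_j|\partial_j\partial_i\Psi|\le C$ for $\|y\|_\infty\le c_0$. The Hessian thus has bounded operator norm. For real $y$ with $\|y\|_\infty\le c_0$, it follows that
\[
\Psi(y)-\nabla\Psi(0)\cdot y\le C\sum_iy_i^2 .
\]
Let $H=\{i<m:|s|\gamma_i>c_0/2\}$ and $\bar V_i=V_i-E_{\tilde Q}V_i$. The last inequality gives $E_{\tilde Q}\exp(2s\sum_{i\notin H}\bar V_i)\le\exp(Cs^2\sum_i\gamma_i^2)$. By Lemma \ref{cluster}(ii) and the definition of $H$,
\[
E_{\tilde Q}\exp\Big(2s\sum_{i\in H}\bar V_i\Big)\le\prod_{i\in H}Ce^{Cs^2g_i+C|s|\gamma_i}\le\exp\Big(Cs^2\sum_i\gamma_i^2\Big).
\]
We conclude by the Cauchy--Schwarz inequality and \eqref{gam}.
\end{proof}

\subsection{Absorbing the error in a Brownian motion}
The coupling in the next lemma drives two filtering problems by the same innovation process. It is related to the martingale embeddings of Eldan, Mikulincer and Zhai \cite{EMZ}.

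\begin{Lemma}\label{far}
Let $W$ be an independent standard Brownian motion, and put $Y(r)=S_M+W(r)$. There is a process $(Y'(r))_{r\ge N}$ with the following properties.
\begin{enumerate}
\item[(i)] It has the law of $(\xi+W(r))_{r\ge N}$, where $\xi$ is $N(\mu,M+v)$ and independent of $W$. Each $Y'(r)$ is a function of $(Y(x))_{x\ge r}$.
\item[(ii)] Outside an event of $\sP$-probability $Ce^{-cu}$, we have $|S_M|\le z_0N/8$ and, for all $r\ge N$, $|Y(r)|\le z_0r/4$ and
\begin{equation}\label{farb}
|Y(r)-Y'(r)|\le CNr\int_r^\infty\frac{x+Y(x)^2}{x^4}\,dx+Ce^{-u}.
\end{equation}
\end{enumerate}
\end{Lemma}

\begin{proof}
By Lemma \ref{lap}(i), $\sE e^{\theta S_M}\le Ce^{CN\theta^2}$ for real $|\theta|\le z_0$. Also $(sW(1/s))_{s>0}$ is a Brownian motion. Hence, outside an event of probability $Ce^{-cu}$, we have $|S_M|\le z_0N/8$ and $\sup_{r\ge N}|W(r)|/r\le z_0/8$. Put $w=M+v$, so that $0<w\le CN$.

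\emph{The conditional mean.} Let $r\ge N$ and $|y|\le z_0r/4$. We claim that
\begin{equation}\label{post}
\Big|\sE(S_M\,|\,Y(r)=y)-\frac{r\mu+wy}{r+w}\Big|\le CN\frac{r+y^2}{r^2}+Ce^{-u}.
\end{equation}
Let $p_r$ be the density of $Y(r)$, and put $t=(y-\mu)/(r+w)$, so that $|t|\le z_0/2$. The conditional mean is $y+rp_r'(y)/p_r(y)$, and the fraction on the left of \eqref{post} is $y-rt$. By Fourier inversion,
\[
2\pi p_r(y)=\int_{\mathbb R}\sE(e^{zS_M})\,e^{rz^2/2-zy}\,d\theta,\qquad z=t+i\theta .
\]
Let $\chi(\theta)$ be the integrand divided by its value at $\theta=0$. The left side of \eqref{post} is then $r|\int\theta\chi\,d\theta|/|\int\chi\,d\theta|$.

We always have $|\chi(\theta)|\le e^{-r\theta^2/2}$. For $|\theta|\le z_0/2$, the choice of $t$ gives $\chi(\theta)=\exp(-(r+w)\theta^2/2+h(z)-h(t))$. Since $|e^p-e^q|\le|p-q|\max(|e^p|,|e^q|)$ for complex $p$ and $q$,
\[
|\chi(\theta)-e^{-(r+w)\theta^2/2}|\le C|\theta|\,(Nt^2+N\theta^2+e^{-u})\,e^{-r\theta^2/2}.
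\]
This remains true for $|\theta|>z_0/2$, because then $N|\theta|^3\ge c$. Put $\Xi=Nt^2+N/r+e^{-u}$. We have $\Xi/\sqrt r\le Cu/\lambda\le C/\tau$, which is small. Integrating, we find $|\int\chi\,d\theta|\ge cr^{-1/2}$ and $|\int\theta\chi\,d\theta|\le C\Xi r^{-3/2}$. As $t^2\le C(r+y^2)/r^2$, this proves \eqref{post}.

\emph{The coupling.} The process $O_s=sY(1/s)$ is the sum of $sS_M$ and an independent Brownian motion. Let $m_s=\sE(S_M|O_x,x\le s)=\sE(S_M|O_s)$. By the innovation theorem \cite[Theorem 7.12]{LS}, $I_s=O_s-\int_0^sm_x\,dx$ is a Brownian motion. Define $O'$ by the linear equation
\[
O'_s=\int_0^s\frac{\mu+wO'_x}{1+wx}\,dx+I_s ,
\]
and put $Y'(r)=rO'_{1/r}$. When $S_M$ is replaced by $\xi$, the process $O$ satisfies this same equation, driven by its own innovation. The solution is unique, so (i) holds.

Put $\epsilon_s=m_s-(\mu+wO_s)/(1+ws)$. Subtracting the equations for $O$ and $O'$ and solving, we get
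\[
O_s-O'_s=(1+ws)\int_0^s\frac{\epsilon_x}{1+wx}\,dx .
\]
For $s\le1/N$ we have $ws\le C$. Now \eqref{post} and the change of variable $x\mapsto1/x$ give \eqref{farb}.
\end{proof}

\subsection{Proof of Theorem \ref{quant}}
Put $L=\log(2n)$. We prove $\|D_n\|_\psi\le KL$ by induction on $n$. The induction step will work for $K\ge K_1$ and $n\ge n_*$, where $n_*$ does not depend on $K$. The smaller values of $n$ are covered by enlarging $K$. We construct two couplings of $S_n$ with $N(0,n)$, and then compare both with the quantile coupling.

\emph{A coupling with a small tail.} Apply Lemma \ref{cut} with $\zeta=S_{\lfloor n/2\rfloor}$, $\xi=S_n-\zeta$ and $\eta$ constant. For $\xi'$, omit the first $q$ terms of $\xi$ and take the integer part. Then $d\le C(q+1)$ and $\beta\le Cne^{-aq}$. As $q$ is arbitrary, $\EE e^{c|\xi-\xi^*|}\le Cn^2$.

Quantile couple the independent variables $\zeta$ and $\xi^*$ with independent Gaussian variables. By the induction hypothesis, the two errors have $\psi$-norm at most $K(L-0.6)$, and they are independent. If $K\ge10/c$, H\"older's inequality shows that the total error $D'$ satisfies
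\begin{equation}\label{c1}
\EE\exp\Big(\frac{|D'|}{K(L-1/2)}\Big)\le4\,(Cn^2)^{1/(10L-5)}\le6 .
\end{equation}

\emph{A coupling with a small typical error.} Let $g=\lceil30L/a\rceil$ and $n_0=n$. While $n_j>L^5$, let $u_j$ be the largest integer with $N_j:=N(u_j)\le n_j/3$, and put $n_{j+1}=n_j-N_j-g$. Then $N_j\ge n_j/4$ and $u_j\ge L^2$, and the procedure stops at an index $J\le CL$. Thus $[1,n]$ is cut into pieces of lengths $N_0,\dots,N_{J-1},n_J$, separated by intervals of length $g$. The number $\rho_j=N_{j+1}+\dots+N_{J-1}+n_J$ lies in $[N_j,3N_j]$.

We transform $S_n$ in successive steps. We say that a step \emph{costs} $x$ if the change has $\psi$-norm at most $x$ once it is set to zero on an event of probability at most $n^{-23}$.
\begin{itemize}
\item Deleting the separating intervals, which contain at most $CL^2$ points, costs $CL$ by \eqref{tail}.
\item Replacing the sums over the pieces by independent copies costs $CL$. To see this, apply Berbee's lemma successively to their integer parts.
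\item Replacing the last sum by an $N(0,n_J)$ variable costs $K\log(2L^5)$, by the induction hypothesis.
\item For $j=J-1,\dots,0$, the sum over piece $j$ plus an independent $N(0,\rho_j)$ variable is replaced by an $N(0,N_j+\rho_j)$ variable. Each of these steps costs $C$.
\end{itemize}
For the last point, use Lemma \ref{far} with $\sP=\PP$, $u=u_j$, $M=N=N_j$ and $r=\rho_j$. Here $\mu=0$ and $|v|\le C$, so correcting the variance costs $C$. The right side of \eqref{farb} is at most
\[
C\Big(1+S_N^2/N+N\sup_{x\ge N}(W(x)/x)^2\Big).
\]
By \eqref{tail}, the restriction of this variable to $\{|S_N|\le z_0N/8\}$ has bounded $\psi$-norm.

Gluing these steps, we obtain an error $D''$ and an event $E$ with $\PP(E^c)\le n^{-22}$ and
\begin{equation}\label{c2}
\|D''{\bf 1}_E\|_\psi\le CL+K\log(2L^5)\le KL/2 .
\end{equation}

\emph{Conclusion.} Write $e^{|x|}=\phi_1(x)+\phi_2(x)$, where $\phi_2$ equals $e^{|x|}$ on $[-10L,10L]$ and is continued by its tangents. Both functions are convex, $\phi_1$ vanishes on $[-10L,10L]$, and $\phi_2$ is $e^{10L}$-Lipschitz. By \eqref{c1}, $\EE\phi_1(D'/(KL))\le6e^{-5}$. By \eqref{c2} and $\|D''\|_2\le C\sqrt n$,
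\[
\EE\phi_2(D''/(KL))\le\sqrt2+C(2n)^{10}n^{1/2}n^{-11}\le3/2 .
\]
The quantile coupling is optimal for both $\phi_1$ and $\phi_2$. Hence $\EE e^{|D_n|/(KL)}\le2$. \qed

\section{Proof of Theorems \ref{main} and \ref{asip} (case $\sigma^2>0$)}\label{S6}

We keep the notation of Section \ref{S5}, and $S(r)$ is the linear interpolation of $(S_k)$.

\subsection{Coupling in one window}
Say that a variable $f$ is \emph{moderate} under a probability $Q$ if
\[
Q(|f|\ge x)\le C\exp\big(-c\min(x^2,x\sqrt u,u\tau)\big)\quad\text{for all }x>0 .
\]
A sum of boundedly many moderate variables is moderate. The property is not affected by changing $f$ on an event of probability $Ce^{-cu\tau}$. Splitting at $|f|=\tau\sqrt u$, and using the Cauchy--Schwarz inequality above this level, we see that
\begin{equation}\label{mod}
f\text{ moderate and }E_Qe^{4|f|}\le e^{Cu}\quad\Longrightarrow\quad E_Qe^{2|f|}\le C .
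\end{equation}

\begin{Proposition}\label{local}
There is a standard Brownian motion $B$ on $[0,2N]$, independent of $\cF_0$, with the following properties.
\begin{enumerate}
\item[(i)] $\PP(\sup_{r\le2N}|S(r)-B(r)|>C\lambda)\le Ce^{-u}$.
\item[(ii)] Fix a good past outside a set of probability $Ce^{-c\ell}$. For any $M$ and any real $|t|\le z_0/2$, put $Q_t=e^{tB(M)-t^2M/2}\,\sP$. There is a number $d$ with $|d|\le C\lambda$ such that, for $F=S_M-B(M)-d$, the variable $F/\sqrt\ell$ is moderate under $Q_t$ and $E_{Q_t}e^{2|tF|}\le C$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Step 1: the construction.} Round each $U_i$ down to a multiple $\hat U_i$ of $1/\ell$. It takes at most $\ell^3$ values. By Berbee's lemma, replace $(\hat U_i)_{i<2u}$ by a copy independent of $\cF_0$. The copy differs from the original on an event $E_0$ of probability at most $\ell^{6u}\alpha(\ell)\le e^{-a\ell/2}$.

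We now modify this copy at the levels $j=\lfloor\log_2(2u)\rfloor,\dots,1,0$, in this order. Before level $j$, its restrictions to the dyadic intervals of length $2^{j+1}$ are independent, and each has the law of the corresponding restriction of $(\hat U_i)$. For each $i<2u$ with $j(i)=j$, apply Lemma \ref{cut} in the interval $[i-2^j,i+2^j[\,\cap[0,2u[$. We take for $\zeta$ the coordinates to the left of $i$, for $\xi$ the coordinate $i$, and for $\eta$ the others. We replace $(\xi,\eta)$ by $(\xi^*,\eta^*)$, and we put
\[
\Delta_i=|\xi-\xi^*|+\ell\,{\bf 1}_{\eta\ne\eta^*},\qquad\Delta=\sum_{1\le i<2u}\Delta_i .
\]
After level $0$ we have independent variables $U_i^*$, with $U_i^*$ distributed as $\hat U_i$.

Quantile couple each $U_i^*$ with an $N(0,\ell-g_i)$ variable $G_i$, and put $R_i=U_i^*-G_i$. By Theorem \ref{quant}, $\|R_i\|_\psi\le C\tau$. Finally, use independent randomness to build a Brownian motion $B$ whose increments over the cores are the $G_i$. All these variables are jointly independent of $\cF_0$.

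Let $U$ and $V$ be as in Lemma \ref{lap}. Let $V'$ be the sum of the increments of $B$ over the gaps of the first $m$ blocks. If $E_0$ does not occur and $\Delta<\ell$, each coordinate has been changed only at its own step. In that case, for all $m$,
\begin{equation}\label{dec}
\Big|U-B(M)-\sum_{i<m}R_i+V'\Big|\le\Delta+1 .
\end{equation}

\emph{Step 2: the size of $\Delta$.} Fix $i$, and let $j=j(i)$. The law of $\Delta_i$ depends only on the law of $(\zeta,\xi,\eta)$, so we may estimate it on the original sequence. For an integer $0\le q\le\ell/2$, let $\xi'$ be the rounded sum over the core of block $i$ deprived of its first $q$ points. Then $|\xi-\xi'|\le Cq$, and
\[
\beta(\zeta,(\xi',\eta))\le\ell^{3\cdot2^j}e^{-a(g_i+q)}\le\ell^{-5\cdot2^j}e^{-aq}.
\]
Lemma \ref{cut} gives $\EE(\Delta_i-Cq)_+\le C\ell^{-4\cdot2^j}e^{-aq}$. Since $\Delta_i\le C\ell$, we deduce that $\EE(e^{2c\Delta_i}-1)\le C\ell^{-4\cdot2^j}$ for a small $c$.

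The density of $Q_t$ is a product of functions of the individual $G_i$ and of $V'$. From level $j$ on, the construction runs independently in the dyadic intervals of length $2^{j+1}$. Hence the $\Delta_i$ with $j(i)=j$ remain independent under $Q_t$. The factor of the density attached to one such interval has ${\mathbb L}^2$-norm at most $\exp(t^2\ell2^j)\le\exp(2^j)$. Since $(e^x-1)^2\le e^{2x}-1$ for $x\ge0$,
\[
E_{Q_t}(e^{c\Delta_i}-1)\le C\ell^{-2\cdot2^j}\exp(2^j)\le1/\ell .
\]
Thus $E_{Q_t}\exp(c\sum_{j(i)=j}\Delta_i)\le(1+1/\ell)^{2u}\le2$. There are at most $C\tau$ levels, so H\"older's inequality gives
\begin{equation}\label{Del}
E_{Q_t}\,e^{c\Delta/\tau}\le2 .
\end{equation}
This holds for almost every past. Taking $t=0$, it holds under $\PP$ as well.

\emph{Step 3: proof of (i).} By \eqref{Del} and the independence of the $R_i$, we have $\Delta+\sum_i|R_i|\le C\lambda<\ell$ outside an event of probability $Ce^{-u}$. By \eqref{tail}, a sum of at most $C\ell$ of the variables $X_1,\dots,X_{2N}$ exceeds $C'\lambda$ in modulus with probability at most $2e^{-2u}$, for $C'$ large. By \eqref{gam} this applies to $V$, and it applies to the partial sums inside a block. Gaussian bounds give the same for $V'$ and for the oscillation of $B$ in a block. As $S_M=U+V$, (i) follows from \eqref{dec} and a union bound.

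\emph{Step 4: proof of (ii).} Discard the pasts that are not regular, and those for which $\sP(E_0)>e^{-a\ell/4}$. Then $Q_t(E_0)\le e^{-c\ell}$ by the Cauchy--Schwarz inequality. By \eqref{Del}, $Q_t(\Delta\ge\ell)\le2e^{-cu\tau}$, and $\Delta/\sqrt\ell$ is moderate.

Under $Q_t$ the $R_i$ are independent, and by the Cauchy--Schwarz inequality their $\psi$-norms are still at most $C\tau$. The variable $V'$ is Gaussian, with variance at most $C\ell$ and mean at most $C\sqrt\ell$ in modulus. Let $d_1=E_{Q_t}(\sum_{i<m}R_i-V')$, so that $|d_1|\le C\lambda$, and put
\[
F_1=U-B(M)-d_1 .
\]
By \eqref{dec} and the classical Bernstein inequality, $F_1/\sqrt\ell$ is moderate under $Q_t$.

Since $8|t|\le c_0/\sqrt\ell$, Lemma \ref{cluster}(i) gives
\begin{equation}\label{crude}
\sE e^{\pm8tU}\le4^u,\qquad\sE e^{\pm8tS_M}\le4^u .
\end{equation}
Hence $E_{Q_t}e^{4|tF_1|}\le e^{Cu}$, and \eqref{mod} gives $E_{Q_t}e^{2|tF_1|}\le C$. Now the probability $\tilde Q$ of Lemma \ref{lap}(ii) is proportional to $e^{tF_1}Q_t$. Therefore, for every event $A$,
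\[
Q_t(A)\le\big(E_{Q_t}({\bf 1}_Ae^{tF_1})\,E_{Q_t}e^{-tF_1}\big)^{1/2}\le C\tilde Q(A)^{1/2}.
\]
By Lemma \ref{lap}(ii), $(V-\tilde d)/\sqrt\ell$ is moderate under $\tilde Q$, and hence also under $Q_t$. Take $d=d_1+\tilde d$. Then $F=F_1+V-\tilde d$, so $F/\sqrt\ell$ is moderate. The last assertion follows from \eqref{crude} and \eqref{mod}.
\end{proof}

\subsection{The replacement step}
Let $W$ be an independent standard Brownian motion. Put $R=3N$ and
\[
Y_M(r)=S(r\wedge M)+W((r-M)_+),\qquad r\ge0 .
\]

\begin{Proposition}\label{step}
Fix a good past outside a set of probability $Ce^{-cu}$. For each $M$ one can construct a process $Y'$, whose law under $\sP$ does not depend on $M$, such that outside an event of $\sP$-probability $Ce^{-cu}$
\begin{align}
|Y_M(r)-Y'(r)|&\le C\lambda&&\text{for }r\le R,\label{near}\\
|Y_M(r)-Y'(r)|&\le CNr\int_r^\infty\frac{x+Y_M(x)^2}{x^4}\,dx+Ce^{-u}&&\text{for }r\ge R.\label{far2}
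\end{align}
\end{Proposition}

\begin{proof}
Let $B$ be as in Proposition \ref{local}, with $W$ independent of $(X,B)$. We keep the good regular pasts to which Proposition \ref{local}(ii) applies, and for which the event in Proposition \ref{local}(i) has $\sP$-probability at most $e^{-u/2}$. Put $\rho=R-M\in[N,3N]$.

\emph{Step 1: the times $r\ge R$.} Apply Lemma \ref{far}, with time shifted by $M$. It gives $(Y'(r))_{r\ge R}$ as a function of $(Y_M(r))_{r\ge R}$. This process is a Brownian motion started at time $R$ from the law $N(\mu,R+v)$, which does not depend on $M$. Since $r/3\le r-M\le r$, \eqref{farb} gives \eqref{far2}. On the same event $|Y_M(x)|\le z_0x/4$ for all $x\ge R$, and so $|Y_M(R)-Y'(R)|\le Cu$.

We shall construct a standard Brownian bridge $B^\circ$ on $[0,R]$, independent of $(Y_M(r))_{r\ge R}$, such that
\begin{equation}\label{bridge}
\sup_{r\le R}\big|Y_M(r)-(r/R)Y_M(R)-B^\circ(r)\big|\le C\lambda
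\end{equation}
outside an event of probability $Ce^{-cu}$. Setting $Y'(r)=(r/R)Y'(R)+B^\circ(r)$ for $r\le R$ then completes the proof.

\emph{Step 2: two conditional laws.} Fix $y$ such that $t=y/R$ satisfies $|t|\le z_0/2$. Let $\Pi$ and $\Pi'$ be the laws of $(X,B)$ whose densities with respect to $\sP$ are proportional to $e^{-(y-S_M)^2/(2\rho)}$ and to $e^{-(y-B(M))^2/(2\rho)}$. Then $\Pi$ is the law given $Y_M(R)=y$. Under $\Pi'$, $(B(r))_{r\le M}$ is the restriction of a Brownian motion conditioned to equal $y$ at time $R$.

As a function of $x$, $-(y-x)^2/(2\rho)$ equals $tx-(x-tM)^2/(2\rho)$ up to a constant. Hence, with $F$ and $d$ from Proposition \ref{local}(ii),
\[
\Pi\propto e^{tF-\xi_1^2}Q_t,\qquad\Pi'\propto e^{-\xi_2^2}Q_t,
\]
where $\xi_2=(B(M)-tM)/\sqrt{2\rho}$ and $\xi_1=\xi_2+(F+d)/\sqrt{2\rho}$. Under $Q_t$, the variable $\xi_2$ is centered Gaussian with variance at most $1$.

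For $1\le p\le u$, let $E_p=\{|F|\le\sqrt{\ell p},\ |\xi_2|\le\sqrt p\}$. Then $Q_t(E_p^c)\le Ce^{-cp}$. On $E_p$ we have $|\xi_1-\xi_2|\le C$, and so $|tF|+|\xi_1^2-\xi_2^2|\le C\sqrt p$. Taking for $p$ a large constant shows that both normalizing constants above are at least $c$. Since $E_{Q_t}e^{2|tF|}\le C$, they are at most $C$, and both densities are bounded in ${\mathbb L}^2(Q_t)$. It follows that, for every event $A$ and $1\le p\le u$,
\begin{equation}\label{lr}
\Pi(A)\le e^{C\sqrt p}\,\Pi'(A)+Ce^{-cp},
\end{equation}
and the same holds with $\Pi$ and $\Pi'$ exchanged.

\emph{Step 3: isoperimetry.} Let $\Phi$ be the standard normal distribution function. In \eqref{lr}, take for $p$ a large constant multiple of $x^2$. Recall that $\Phi(\kappa-x)\ge e^{\kappa x/2}\Phi(-x)$ for $x\ge2\kappa>0$. We obtain a constant $\kappa$ and a number $x_1=c\sqrt u$ such that, for $2\kappa\le x\le x_1$,
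\[
\Pi'(A)\le\Phi(-x)\quad\Longrightarrow\quad\Pi(A)\le\Phi(\kappa-x),
\]
and likewise with $\Pi$ and $\Pi'$ exchanged. We claim that, for every $A$,
\begin{equation}\label{trade}
\Pi(A)\le\Phi\big(\Phi^{-1}(\Pi'(A))+4\kappa\big)+\Phi(\kappa-x_1).
\end{equation}
If $\Pi'(A)\le\Phi(-2\kappa)$, apply the implication with the largest possible $x\le x_1$. If $\Pi(A)\ge\Phi(2\kappa)$, apply the exchanged implication to $A^c$ in the same way. In the remaining case \eqref{trade} is obvious.

Under $\Pi'$, the law of $B$ is a Gaussian measure on $C([0,M])$, with pointwise variances at most $M$. The unit ball of its Cameron--Martin space therefore lies in the uniform ball of radius $\sqrt M$. Let $A$ be a closed set of paths, and $A^+$ its closed uniform neighborhood of radius $4\kappa\sqrt M$. The isoperimetric inequality of Borell and Sudakov--Tsirelson \cite{Bo} states that
\[
\Pi'(B\in A^+)\ge\Phi\big(\Phi^{-1}(\Pi'(B\in A))+4\kappa\big).
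\]
With \eqref{trade}, this gives $\Pi(B\in A)\le\Pi'(B\in A^+)+Ce^{-cu}$. By Strassen's theorem \cite{St}, the laws of $B$ under $\Pi$ and $\Pi'$ can be coupled so that the two paths are within $4\kappa\sqrt M\le C\lambda$ of each other, outside an event of probability $Ce^{-cu}$.

\emph{Step 4: the bridge.} Given $Y_M(R)=y$ and $B$, use this coupling to draw a path $\hat B$ on $[0,M]$, whose law given $y$ is that of $B$ under $\Pi'$. If $|y|>z_0R/2$, which has probability at most $Ce^{-cu}$, draw $\hat B$ from that law independently of $B$. For $M\le r\le R$, put
\[
\hat B(r)=Y_M(r)+(\hat B(M)-S_M)(R-r)/\rho .
\]
This is the segment from $\hat B(M)$ to $y$, plus the bridge of $W$ on $[0,\rho]$. That bridge, and the increments of $W$ after time $\rho$, are independent of everything used to draw $\hat B$ on $[0,M]$. Hence, given $(Y_M(r))_{r\ge R}$, the process $\hat B$ is a Brownian motion conditioned on $\hat B(R)=y$. So $B^\circ(r)=\hat B(r)-ry/R$ has the required law and independence. Finally,
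\[
\sup_{[0,R]}|Y_M-\hat B|\le\sup_{[0,M]}|S-B|+\sup_{[0,M]}|B-\hat B|,
\]
which proves \eqref{bridge}.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
Let $u\ge\log n$. We shall couple the sequence with a standard Brownian motion $B$, independent of $\cF_0$, so that
\begin{equation}\label{goal}
\PP\Big(\max_{k\le n}|S_k-B(k)|>C\lambda\Big)\le Cne^{-cu}.
\end{equation}
The theorem follows by taking $u=\lceil C'x\rceil$ with $C'$ large. The required measurability is obtained by drawing $(B(k))_{k\le n}$, by means of $\delta$, from its conditional law given $(X_i)_{i\le n}$.

\emph{The chain of couplings.} Let $K=\lceil n/N\rceil$. For $1\le k\le K$, \emph{state} $k$ consists of a copy of $(X_i)_{i\le kN}$ and of an independent Brownian motion. Its path $Y^k$ follows the partial sums of the copy up to time $kN$, and continues with the increments of that Brownian motion. State $K$ uses the given sequence, so $Y^K=S$ on $[0,n]$.

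Let $1\le k<K$. Let $\vartheta_k$ be the first of the times $(k-1)N+j\ell$, $0\le j\le u-2$, at which the shifted past is good. If there is none, let $\vartheta_k$ be the last of these times. It is a stopping time.

A good time exists with high probability. Indeed, $\|\Theta(S_\ell)\|_\infty\le e^{C\ell/\tau}$. So \eqref{cov} gives $\EE(\Theta(S_\ell)|\cF_{-\ell})\le C_*+1$ outside an event of probability $e^{-c\ell}$. When this bound holds, Markov's inequality shows that, given $\cF_{-\ell}$, the past at time $0$ is good with probability at least $1/2$. Hence none of the $u-1$ times is good with probability at most $2^{1-u}+ue^{-c\ell}$. By stationarity and a union bound, Proposition \ref{step} applies to the past at time $\vartheta_k$ outside an event of probability $Ce^{-cu}$.

We couple states $k$ and $k+1$ as follows. They share the same sequence up to time $\vartheta_k$. Given this past, their increments after $\vartheta_k$ have the laws of $Y_M$ and $Y_{M+N}$, where $M=kN-\vartheta_k\in[2\ell,N]$. When Proposition \ref{step} applies, we glue its two couplings along $Y'$. Otherwise we continue the two states independently.

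We also couple state $1$ with a Brownian motion $Y^0=B$. On $[0,N]$ it is the one given by Proposition \ref{local}, and after time $N$ it has the increments of $Y^1$. It is independent of $\cF_0$, and $\sup|Y^1-Y^0|\le C\lambda$ outside an event of probability $Ce^{-u}$. Now glue all these couplings. All the states share the variables $(X_i)_{i\le0}$.

Outside an event of probability $Cne^{-cu}$, all the coupling bounds hold, and in addition
\begin{equation}\label{incr}
|Y^j(\vartheta_k+r)-Y^j(\vartheta_k)|^2\le Cr(u+\log r)
\end{equation}
for $r\ge R$, $1\le k<K$ and $j\in\{k,k+1\}$. To check \eqref{incr}, replace $\vartheta_k$ by each of its possible values. The increment is then distributed as $S_M+W(r-M)$ for some $M$. Apply \eqref{tail} with $x=\sqrt{Nu}$ to the first term, and the reflection principle on dyadic ranges of $r$ to the second. From now on we work outside this exceptional event.

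\emph{Summing the errors.} Fix a real $x\in[0,2n]$, and put $d_k=x-\vartheta_k$. The difference $|Y^{k+1}(x)-Y^k(x)|$ vanishes if $d_k\le0$. If $0<d_k<R$, it is at most $C\lambda$ by \eqref{near}, and this concerns at most four values of $k$. If $d_k\ge R$, \eqref{far2} bounds it by
\[
CNd_k\int_{d_k}^\infty\frac{r+\omega(x,r)^2}{r^4}\,dr+Ce^{-u},
\]
where $\omega(x,r)$ is the maximum of $|Y^j(\vartheta_k+r)-Y^j(\vartheta_k)|$ over the $k$ with $R\le d_k\le r$ and over $j\in\{k,k+1\}$. The sum of $Nd_k$ over these $k$ is at most $Cr(r\wedge n)$. Therefore
\begin{equation}\label{sum}
\max_{j\le K}|Y^j(x)-B(x)|\le C\lambda+C\int_R^\infty\Big(1+\frac{\omega(x,r)^2}r\Big)\frac{r\wedge n}{r^2}\,dr .
\end{equation}
By \eqref{incr}, the range $r\ge n$ contributes at most $Cu$, and the range $r\le u^4$ at most $Cu\tau\le C\lambda$. The range $u^4\le r\le n$ contributes at most $Cu\log n\le Cu^2$. This gives a first, crude bound: $|Y^j-B|\le Cu^2$ on $[0,2n]$ for all $j$.

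We feed this bound back into \eqref{sum}. Let $x\le n$ be an integer, and put
\[
\omega_B(x,r)=\sup\{|B(y)-B(x)|:y\ge0,\ |y-x|\le r\}.
\]
For $u^4\le r\le n$, we have $\omega(x,r)\le2\omega_B(x,r)+Cu^2\le2\omega_B(x,r)+C\sqrt r$. Hence
\[
|S_x-B(x)|\le C\lambda+Cq_x(B)^2,\qquad q_x(B)^2=\int_1^n\frac{\omega_B(x,r)^2}{r^2}\,dr .
\]
The functional $q_x$ is a seminorm, and $\EE q_x(B)^2\le C\log n$. For an absolutely continuous function $h$, with $h'=0$ on the negative axis, we have $\omega_h(x,r)\le\int_0^r(|h'(x+s)|+|h'(x-s)|)\,ds$. By Hardy's inequality, $q_x(h)\le C\|h'\|_2$. Gaussian concentration now gives $\PP(q_x(B)^2>Cu)\le e^{-u}$. A union bound over $x$ proves \eqref{goal}. \qed

\subsection{End of the proof of Theorem \ref{asip}}
Let $n_0=0$ and $n_j=2^{2^j}$ for $j\ge1$. Apply Theorem \ref{main} on $]n_{j-1},n_j]$ with $x=p2^{j+1}$, using independent uniform variables $\delta_j$ extracted from $\delta$. The Gaussian vector of stage $j$ is independent of $\cF_{n_{j-1}}\vee\sigma(\delta_i,i<j)$, and hence of the earlier vectors. So the $Z_i$ are independent.

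Let $H_j$ be the maximal error of stage $j$. Then $\PP(H_j>C_pj2^j)\le\exp(-p2^{j+1})$, where $C_p$ may depend on $p$. By the Borel--Cantelli lemma, $H_j=O(j2^j)$ almost surely. Since $\|H_j\|_{2p}\le C_pn_j$, the Cauchy--Schwarz inequality gives $\|H_j\|_p=O(j2^j)$. For $n_{j-1}<n\le n_j$, the error up to time $n$ is at most $H_1+\dots+H_j$, and $j2^j=O(\log n\log\log n)$. \qed

\section{Proof of Theorem \ref{lower}}\label{S7}

We construct a geometrically mixing sequence in which a run of $h$ large values has probability at least $\exp(-Ch/\log h)$. The building block is a random finite set. Its law is defined by an inclusion--exclusion formula, in the spirit of Shearer's measure \cite{Sh}.

\begin{Lemma}\label{mol}
For every large $m$ there is a random subset $\Gamma$ of $\{1,\dots,m\}$ with the following properties.
\begin{enumerate}
\item[(i)] $\PP(\Gamma\ne\emptyset)\le Cm^3e^{-m/16}$.
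\item[(ii)] $\PP(\Gamma=\{1,\dots,m\})\ge\frac12\exp(-m^2/(16+\log m))$.
\item[(iii)] If $\Gamma_-$ and $\Gamma_+$ are the parts of $\Gamma$ on the two sides of an interval of $d\ge1$ points, then $\beta(\Gamma_-,\Gamma_+)\le Cm^3e^{-md/128}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Consider signed measures on the subsets of $\{1,\dots,m\}$, and write $[A]$ for the unit mass at $A$. Define a commutative bilinear product by $[A][A']=[A\cup A']$, with unit $1=[\emptyset]$. The total mass is multiplicative, the total variation norm is submultiplicative, and a product of nonnegative measures is nonnegative.

Let $I$ be an interval of $x$ points. Put $L=16+\log x$, $f(x)=x/L$ and $r=\lfloor L/16\rfloor$. Note that $f(x)\ge1/16$, $x/L^2\ge1/256$ and $2^r\le2m$. Cut $I$ into $r$ consecutive pieces $P_1,\dots,P_r$, of sizes between $x/(2r)$ and $2x/r\le64f(x)$. Define
\[
\epsilon_I=e^{-mf(x)},\qquad\nu_I=\epsilon_I\prod_{j=1}^r([P_j]-1),\qquad\pi=\prod_I(1+\nu_I),
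\]
the last product being over all intervals. The measure $\pi$ has mass $1$. We show that it is nonnegative.

Let $A\ne I$ be a union of pieces of $I$. Let $J_1,\dots,J_q$ be its maximal intervals, of sizes $x_1,\dots,x_q$. We claim that
\begin{equation}\label{gain}
\sum_{i\le q}f(x_i)\le f(x)-\max(q,1)/128 .
\end{equation}
This is clear for $q=0$. For $q\ge1$, at least $q/2$ pieces are missing, so $\sum_ix_i\le x(1-4q/L)$. Put $h_i=\log(x/x_i)$. Then $h_i\le\log(2r)\le L/2$ and $x_ih_i\le x$. Hence
\[
f(x_i)=\frac{x_i}{L-h_i}\le\frac{x_i}L+\frac{2x}{L^2}.
\]
Summing over $i$ gives $\sum_if(x_i)\le f(x)-2qx/L^2$, and \eqref{gain} follows.

List the intervals by nondecreasing size. Let $\pi_k$ and $\pi_k^+$ be the products of $1+\nu_I$ and of $1+\epsilon_I[I]$ over the first $k$ intervals. If $J$ is one of these, then $\epsilon_J[J]\pi_k^+\le2\pi_k^+$, because $[J]^2=[J]$. Let $I$ be the next interval. By \eqref{gain}, each set $A$ as above satisfies
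\[
\epsilon_I[A]\pi_k^+\le2^qe^{-m\max(q,1)/128}\pi_k^+\le2e^{-m/128}\pi_k^+ .
\]
Now $\nu_I-\epsilon_I[I]$ is a sum of at most $2m$ terms $\pm\epsilon_I[A]$, and
\[
\pi_{k+1}-\pi_{k+1}^+=(\pi_k-\pi_k^+)(1+\epsilon_I[I])+\pi_k(\nu_I-\epsilon_I[I]).
\]
There are at most $m^2$ intervals. By induction on $k$,
\[
|\pi_k-\pi_k^+|\le6km\,e^{-m/128}\,\pi_k^+\le\pi_k^+/2 .
\]
Thus $\pi$ is a probability, and we let $\Gamma$ have law $\pi$. The last bound gives (ii). Property (i) follows from $\|\nu_I\|\le2me^{-m/16}$.

For (iii), let $D$ be the separating interval. The map $A\mapsto A\setminus D$ induces a multiplicative map on measures. Suppose that $I$ meets both sides of $D$. If $d\ge128f(|I|)$, then $D$ contains a whole piece of $I$, and the image of $\nu_I$ is zero. Otherwise $\|\nu_I\|\le2me^{-md/128}$. The remaining intervals contribute a tensor product $\pi_-\otimes\pi_+$ of signed measures of mass $1$ and norm at most $2$. So the law of $(\Gamma_-,\Gamma_+)$ is within $Cm^3e^{-md/128}$ of $\pi_-\otimes\pi_+$. Its marginals are then within the same distance of $\pi_-$ and $\pi_+$, and (iii) follows.
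\end{proof}

\emph{The sequence.} Replace each point of $\{1,\dots,m\}$ by $m$ consecutive sites, so that $\Gamma$ becomes a subset of $]0,m^2]$. For $m\ge m_0$ and $j\in\mathbb Z$, let $\Gamma_{m,j}\subset\,]j,j+m^2]$ be independent translated copies of these sets. Let $\xi_i$ be the indicator that $i$ belongs to their union. By Lemma \ref{mol}(i), we can choose $m_0$ so that $\EE\xi_0\le1/4$. Let $(\varepsilon_i)$ be i.i.d.\ symmetric signs, independent of the sets, and put
\[
X_i=\xi_i-\EE\xi_i+\varepsilon_i/4 .
\]
This sequence is stationary and centered, and it takes four values. Moreover ${\rm Var}\,S_n\ge n/16$, and $X_i\ge1/2$ whenever $\xi_i=1$.

Consider the traces of $\Gamma_{m,j}$ on $]-\infty,0]$ and on $[k,\infty[$. Their $\beta$-coefficient vanishes except for at most $m^2$ values of $j$. For these values it is at most $Cm^3e^{-c(k+m)}$. This follows from Lemma \ref{mol}(i) if $k<6m$, and from Lemma \ref{mol}(iii), with $md\ge k/2$, if $k\ge6m$. The coefficient $\beta$ is subadditive over independent pairs \cite[Theorem 6.2]{Br}. Therefore
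\[
\beta(k)\le C\sum_mm^5e^{-c(k+m)}\le Ce^{-ck}.
\]
In particular $\sigma^2$ exists, and $\sigma^2\ge1/16$.

\emph{The lower bound.} We use an Erd\H os--R\'enyi type argument. Let $m=\lfloor\frac12(\log n\log\log n)^{1/2}\rfloor$ and $h=m^2$. For large $n$, Lemma \ref{mol}(ii) shows that each $\Gamma_{m,j}$ fills its interval with probability at least $n^{-1/2}/2$. These events are independent. So, with probability at least $1-e^{-\sqrt n/4}$, there is $j\in[0,n-h]$ with $S_{j+h}-S_j\ge h/2$.

On the other hand, with probability at least $1-n^{-2}$, all the increments $T_{j+h}-T_j$ with $j\le n$ are $O(\sqrt{h\log n})$, which is $o(h)$. When both events occur, $\max_{k\le n}|S_k-T_k|\ge(1/4-o(1))h$. Since $h\sim\frac14\log n\log\log n$, the Borel--Cantelli lemma ends the proof. \qed

\section{The degenerate case}\label{S8}

Suppose that $\sigma^2=0$, so that $T_k=0$. In this case Proposition 7.1 of \cite{DMR} states that, for $q\ge1$,
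\[
\EE|S_n|^q\le q(2\|X_0\|_\infty)^q\sum_{k\ge0}(k+1)^{q-1}\|\EE_0X_k\|_1 .
\]
We apply it after scaling so that $\|X_0\|_\infty=1$. By \eqref{GM} and \eqref{cov}, it gives $\|S_n\|_q\le Cq$, and hence $\sup_n\|S_n\|_\psi\le C$. Theorem \ref{quant} follows at once. A union bound gives Theorems \ref{main} and \ref{asip}, with the smaller rate $\log n$.

\end{document}
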